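# A multi-level Wegner estimate for the Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Anderson model on a box $\Lambda\subset\mathbb Z^d$ above a fixed size, we show that the probability of finding an eigenvalue in each of $n$ separated sets $I_1,\dots,I_n$ is at most $C\prod_k(|I_k||\Lambda|)$. The bound holds in every dimension, at every disorder and at all energies, with no localization assumption. It answers a question of Aizenman and Warzel and gives the decorrelation estimate at distinct energies with no logarithmic loss. We also deduce that, in the localized regime, the current–current correlation measure and the ac-conductivity measure have densities.

## 1. Introduction

Let $\Lambda$ be a box in $\mathbb Z^d$, a discrete torus, or $\mathbb Z^d$ itself. On $\ell^2(\Lambda)$ let
$$(Hu)(x)=\sum_{y\in\Lambda,\ y\sim x}u(y)+V_xu(x).$$
Throughout, the $V_x$ are independent, take values in $[-M,M]$, and have densities bounded by $\rho$. Write
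$$P_I=\mathbf 1_I(H),\qquad N(I)=\operatorname{Tr}P_I,\qquad \mu_x(I)=\langle\delta_x,P_I\delta_x\rangle .$$
For an interval $I$, the estimates of Wegner [We] and Minami [Mi] are
$$\mathbb E\,\mu_x(I)\le\rho|I|,\qquad \mathbb E\big[N(I)(N(I)-1)\big]\le(\pi\rho|I||\Lambda|)^2 .$$
We study the analogous problem for eigenvalues near several *different* energies.

### Previous results

**Joint distribution of levels.** Aizenman and Warzel [AW] showed that the natural bound $C\prod_k(|I_k||\Lambda|)$ fails on two sites, where the joint density of the eigenvalues blows up at a nonzero energy difference. They proved the bound on the event that the squared eigenfunctions are quantitatively linearly independent. They asked whether the singularity is rounded off in larger systems, and whether this independence is typical. Fishman, Krivolapov and Soffer [FKS2, Conjecture 3] conjectured a bounded joint density, in order to control small divisors in the nonlinear Anderson model. For small divisor results in $d=1$, see [FKS1, LW].

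**Decorrelation.** Consider a box of side $\ell\asymp L^\alpha$, $0<\alpha<1$, and windows of width $L^{-d}$ around two energies $E\ne E'$ in the localized regime. Klopp [Kl] bounded the probability that both windows contain an eigenvalue by

- $C(\ell/L)^{2}e^{(\log L)^\beta}$ if $d=1$, for $\beta\in(1/2,1)$;
- $C(\ell/L)^{2d}(\log L)^C$ in any dimension, provided $|E-E'|>2d$.

The extensions [Tr, Sh, HKS] are one-dimensional or also require a large separation.

The preprint [Kr] announces independence of the limiting Poisson processes for all $E\neq E'$. Its argument applies a Minami bound to the union of the two windows (hypothesis (20) there). Minami's estimate concerns intervals, and the example of [AW] shows that it does not extend to such unions in general. Theorem 1 below supplies the required bound on the lattice.

**Conductivity.** Klein, Lenoble and Müller [KLM] defined the ac-conductivity as a measure and left open whether it has a density. Bellissard and Hislop [BH] obtained a density for the current–current correlation measure. Their result needs strong disorder and an analytic single-site density, and it excludes a strip around the diagonal. Existence of the density in the strip is part of their Problem 1. For the behaviour at coincident energies, see [CGH].

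### New results

**Theorem 1.** Let $d\ge1$ and $n\ge2$. There are $L_0=L_0(n,d)$ and $C=C(n,d,M,\rho)$ with the following property. Let $\Lambda$ be $\mathbb Z^d$, or a box or torus with all sides at least $L_0$. Let $0<\gamma\le1$, and let $I_1,\dots,I_n$ be bounded Borel sets at mutual distance at least $\gamma$. Then for all $x_1,\dots,x_n\in\Lambda$,
$$\mathbb E\prod_{k=1}^n\mu_{x_k}(I_k)\le C\gamma^{-n(n-1)}\prod_{k=1}^n|I_k| .\tag{1}$$
In particular, for finite $\Lambda$,
$$\mathbb P\{N(I_k)\ge1\text{ for all }k\}\le\mathbb E\prod_{k=1}^nN(I_k)\le C\gamma^{-n(n-1)}\prod_{k=1}^n\big(|I_k||\Lambda|\big).\tag{2}$$

By the example of [AW], some lower bound on the size of $\Lambda$ is necessary. In Klopp's setting, (2) gives $C(\ell/L)^{2d}$ for all $E\ne E'$ and all $d$.

**Corollary 2 (resonances).**

(a) Let $\Lambda$ be finite and as in Theorem 1, with eigenvalues $\lambda_j$. For $c\in\mathbb R^n$ with $\|c\|_\infty\ge1$, $t\in\mathbb R$ and $\varepsilon>0$,
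$$\mathbb P\Big\{\Big|\sum_kc_k\lambda_{j_k}-t\Big|\le\varepsilon\text{ for some distinct }j_1,\dots,j_n\Big\}\le C|\Lambda|^n\varepsilon^{1/(n^2-n+1)} .$$

(b) On $\mathbb Z^d$, the distinct eigenvalues of $H$ are almost surely algebraically independent over $\mathbb Q$.

In the next two results the $V_x$, $x\in\mathbb Z^d$, are identically distributed, and $\mathcal J$ is an open interval. Let $G_\Lambda$ denote the Green function. The usual localization condition is that, for some $s\in(0,1)$ and $C,c>0$,
$$\mathbb E|G_\Lambda(x,y;z)|^s\le Ce^{-c|x-y|}\quad\text{for all boxes }\Lambda,\ x,y\in\Lambda,\ \operatorname{Re}z\in\mathcal J.\tag{FM}$$
It implies pure point spectrum in $\mathcal J$. It holds with $\mathcal J=\mathbb R$ at large disorder, and at every disorder if $d=1$ [AM, AW2]. Put $Q_r=[-r,r]^d\cap\mathbb Z^d$.

**Corollary 3 (independence).** Assume (FM). Let $E_1,\dots,E_n\in\mathcal J$ be distinct points at which the integrated density of states has a positive derivative. Let $\lambda_j$ be the eigenvalues on $Q_L$. As $L\to\infty$, the point processes $\xi_L^k=\sum_j\delta_{|Q_L|(\lambda_j-E_k)}$ converge jointly to independent Poisson processes.

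On $\mathbb Z^d$, let $X_1$ be multiplication by the first coordinate and $\dot X=i[H,X_1]$. The current–current correlation measure is the finite symmetric positive measure on $\mathbb R^2$ given by
$$\Phi(I\times J)=\mathbb E\langle\delta_0,P_J\dot XP_I\dot XP_J\delta_0\rangle .$$
By [KLM], the zero-temperature conductivity measure at a localized Fermi energy $E_F$ is
$$\Sigma_{E_F}(B)=\pi\int_{\min(E,E')\le E_F<\max(E,E')}\frac{\mathbf 1_B(E-E')}{|E-E'|}\,\Phi(dE,dE').\tag{3}$$

**Theorem 4 (conductivity).**

(a) If the spectrum in $\mathcal J$ is almost surely pure point, then $\Phi$ is absolutely continuous on $(\mathbb R\times\mathcal J)\cup(\mathcal J\times\mathbb R)$.

(b) Under (FM), its density there is at most $C|E-E'|^{-2}$.

(c) Under (FM), for $E_F\in\mathcal J$, the measure $\Sigma_{E_F}$ is absolutely continuous on $\{|\nu|<2\operatorname{dist}(E_F,\mathbb R\setminus\mathcal J)\}$, with density at most $C\nu^{-2}$. At large disorder, or if $d=1$, it is absolutely continuous on all of $\mathbb R$.

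Our constants blow up as energies merge. Thus the boundedness conjectured in [FKS2] is obtained only away from the diagonals, and we do not prove Mott's low-frequency asymptotics.

### Method

Our averaging step resembles the mechanism behind the finite-rank Minami estimate of Hislop and Krishna [HK], which builds on [CGK]. To bound the expectation of a product, one replaces one factor by a quantity that does not depend on a chosen finite-rank part of the potential. The cost depends only on the rank. One then applies spectral averaging to the other factor.

In [HK] the replaced factor is an eigenvalue count. Here it is the inverse Jacobian of $n$ eigenvalues with respect to the potential at $n$ sites, and the replacement costs $n$ powers of $\eta$ in the probability of an $\eta$-degeneracy. We can afford this because of Proposition 6. It shows that on a large but *fixed* cube, squares of solutions are linearly dependent up to an error $\eta$ only with probability $O(\eta^K)$, with $K$ as large as we wish.

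The role of the Jacobian comes from [AW, Kl]. Probabilistic unique continuation on the lattice was developed for Bernoulli potentials in [DS, LLZ]. We need a different version, with a fixed cube and a threshold tending to zero. Its proof is modelled on De Giorgi's density estimate for minimal surfaces.

## 2. Unique continuation on a fixed cube

Put $b=2M+4d$ and $\partial Q_r=Q_r\setminus Q_{r-1}$. The interval $\mathcal E=[-M-2d,M+2d]$ contains the spectrum. For $E\in\mathcal E$ and $|v_x|\le M$, consider the equation
$$\sum_{y\sim x}u(y)=(E-v_x)u(x).\tag{4}$$

We use the standard cone property (see [LZ]). Suppose (4) holds at $x+e$, where $e$ is a unit lattice vector. Solving for $u(x)$ shows that some $x'\neq x$, equal or adjacent to $x+e$, satisfies $|u(x')|\ge|u(x)|/b$. We call $x\to x'$ a *step in direction $e$*. A step advances by 1 or 2 along $e$, changes each other coordinate by at most 1, and has graph length at most 2.

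Fix $R$. A *solution* for $v\in[-M,M]^{Q_R}$ is a pair $(E,u)$, with $E\in\mathcal E$ and $u:Q_{R+1}\to[-1,1]$, that satisfies (4) on $Q_R$. No boundary condition is imposed.

A family $(\mathcal A_\varepsilon)_{0<\varepsilon\le1}$ of subsets of $[-M,M]^{Q_R}$ is *$K$-thin* if the open $\varepsilon$-neighbourhood of $\mathcal A_\varepsilon$ in $\mathbb R^{Q_R}$, for the sup norm, has Lebesgue measure $O(\varepsilon^K)$. Only small $\varepsilon$ matters, and finite unions of $K$-thin families are $K$-thin.

In Sections 2 and 3, constants $C$ may depend on all fixed parameters, including $R$, but not on the small parameters $\tau$ and $\eta$. Constants with subscripts depend only on those subscripts.

**Lemma 5.** For every $K\ge1$ there is $R_1(d,K)$ such that, for $R\ge R_1$, the following family is $K$-thin: $\mathcal U_\tau$ is the set of $v$ having a solution with
$$|u(0)|\ge\tau^{1/4}\qquad\text{and}\qquad\#\{x\in Q_R:|u(x)|>\tau\}\le R^{d-1/2}.$$

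*Proof.* Let $\tau$ be small. For a solution, put
$$w(x)=\frac{\log_+(|u(x)|/\tau)}{\log(1/\tau)}\in[0,1].$$
For a function $f$, let $f^*(y)$ be its maximum over $y$ and the neighbours of $y$.

**Step 1.** We show that, outside a $K$-thin family, every solution satisfies
$$\sum_{Q_r}(w^*-w)\le3^d\Big(\sum_{\partial Q_{r+1}}w+K+2\Big),\qquad1\le r\le R.\tag{5}$$

Fix $r$, and suppose that $v$ has a solution violating (5). For $x\in Q_{r+1}$, let $a(x)$ be the least element of $\{1,2,4,\dots\}$ that is at least $|u(x)|/\tau$. Let $U(x)$ be an integer nearest to $u(x)/\tau$, and let $E'\in\tau\mathbb Z$ be nearest to $E$.

Since $\tau^{-w}\le a\le2\tau^{-w}$, the failure of (5) gives
$$\prod_{\partial Q_{r+1}}a\ \cdot\ \prod_{Q_r}(a/a^*)^{1/3^d}\le C\tau^{K+2}.\tag{6}$$
Since $\tau|U|\le2$, equation (4) shows that every $v'$ within $\tau$ of $v$ satisfies
$$\Big|\sum_{z\sim y}U(z)-(E'-v'_y)U(y)\Big|\le C,\qquad y\in Q_r.\tag{7}$$
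We also have
$$|U|\le a,\qquad |U|\ge a/2\ \text{ wherever }a\ge2,\qquad\Big|\sum_{z\sim y}U(z)\Big|\le Ca(y)\quad(y\in Q_r).\tag{8}$$

Given $(a,U,E')$, each $v'_y$ with $y\in Q_r$ lies in an interval of length $C/a(y)$. This follows from (7) and (8) if $a(y)\ge2$, and from $|v'_y|\le M+1$ if $a(y)=1$. So the possible $v'$ have measure at most $C\prod_{Q_r}a^{-1}$.

Next we count the $U$ satisfying (8) for a given $a$. Split $Q_r$ into the $3^d$ residue classes modulo $3\mathbb Z^d$. Some class $Y$ satisfies
$$\prod_Y(a/a^*)\le\prod_{Q_r}(a/a^*)^{1/3^d}.$$
For each $y\in Y$ with $a^*(y)>a(y)$, choose a neighbour $z_y$ with $a(z_y)=a^*(y)$. Distinct points of $Y$ have no common neighbour.

First choose $U$ away from the points $z_y$, with at most $3a(x)$ choices at $x$. The last condition in (8) then leaves at most $Ca(y)$ choices for $U(z_y)$. Hence the number of $U$ is at most
$$C\prod_{Q_{r+1}}a\ \cdot\ \prod_Y(a/a^*).$$

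Multiplying the two bounds and using (6), each pair $(a,E')$ contributes measure at most $C\tau^{K+2}$. There are $O(\tau^{-1})$ choices of $E'$. The number of choices of $a$ is at most a fixed power of $C\log(1/\tau)$, which is also $O(\tau^{-1})$. Summing over $r$ completes Step 1.

**Step 2.** We show that, for $R$ large and then $\tau$ small, no solution as in the definition of $\mathcal U_\tau$ satisfies (5). Suppose one does, and put $m(r)=\sum_{Q_r}w$.

Take $\lfloor R/4\rfloor$ steps from $0$ in direction $e_1$. The visited points, including $0$, are distinct and lie in $Q_{R/2}$. At each of them $|u|\ge b^{-R}\tau^{1/4}\ge\tau^{1/2}$, so $w\ge1/2$. Therefore
$$m(r)\ge R/8\qquad\text{for }r\ge R/2.\tag{9}$$

A finite nonempty set $A\subset\mathbb Z^d$ has at least $|A|^{1-1/d}$ boundary edges. Applying this to the level sets of a finitely supported $g\ge0$ gives
$$\sum g\le|\operatorname{supp}g|^{1/d}\sum_{\{x,y\}:\,x\sim y}|g(x)-g(y)|.$$
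Take $g=w\mathbf 1_{Q_r}$ with $R/2\le r\le R$. Its support has at most $R^{d-1/2}$ points. The sum over edges is at most $2d\sum_{Q_r}(w^*-w)+2d\sum_{\partial Q_r}w$. By (5),
$$m(r)\le C_dR^{1-\frac1{2d}}\big(m(r+1)-m(r-1)+K+2\big).$$
By (9), the term $K+2$ contributes at most $m(r)/2$ once $R$ is large in terms of $d$ and $K$. Thus
$$m(r+1)\ge\big(1+(2C_d)^{-1}R^{-1+\frac1{2d}}\big)\,m(r-1).$$
Starting from $m(\lceil R/2\rceil)\ge1$ and iterating at least $R/5$ times, we get $m(R+1)\ge\exp(c_dR^{1/(2d)})$. For large $R$ this contradicts $m(R+1)\le(2R+3)^d$. ∎

## 3. Linear independence of squared solutions

For $\alpha\in(0,1]$, let $\mathcal B_\eta$ be the set of $v\in[-M,M]^{Q_R}$ for which there are solutions $(E_1,u_1),\dots,(E_n,u_n)$ and $c\in[-1,1]^n$ with
$$|c_1|=1,\qquad|u_1(0)|\ge\alpha,\qquad|E_1-E_k|\ge\eta^{1/n}\ \ (k\ge2),\qquad\max_{Q_R}\Big|\sum_kc_ku_k^2\Big|\le\eta.$$
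This set is compact.

**Proposition 6.** For every $K\ge1$ there is $R=R(n,d,K)\ge n$ such that $(\mathcal B_\eta)$ is $K$-thin for every $\alpha\in(0,1]$.

*Proof.* Put
$$\tau=\eta^{1/(n(n+1))},\qquad\eta_j=\eta\,\tau^{-j}.$$
We take $R$ large in terms of $n,d,K$, and then $\eta$ small. By Lemma 5 with exponent $n(n+1)K$, the $\eta$-neighbourhood of $\mathcal U_\tau$ has measure $O(\eta^K)$.

It remains to treat $v\in\mathcal B_\eta\setminus\mathcal U_\tau$. For small $\eta$ we have $\alpha\ge\tau^{1/4}$, so $|u_1|>\tau$ at more than $R^{d-1/2}$ points of $Q_R$. For large $R$, at least $\frac12R^{d-1/2}$ of these points lie in $Q_{R-n}$.

**Step 1: finding many pivots.** Write $u=(u_1,\dots,u_n)$. For $0\le j\le n-1$, define a symmetric bilinear form on $\mathbb R^n$ by
$$q_j(\xi,\zeta)=\sum_{k=1}^nc_k\,\xi_k\zeta_k\prod_{i=2}^{j+1}(E_k-E_i),$$
and put $q_j[x,y]=q_j(u(x),u(y))$. For $y\in Q_R$ and $j\le n-2$, equation (4) gives
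$$q_{j+1}[y,y]=(v_y-E_{j+2})\,q_j[y,y]+\sum_{z\sim y}q_j[y,z].\tag{10}$$

Let $x\in Q_{R-n}$ satisfy $|u_1(x)|>\tau$. Consider the statement
$$|q_j[y,y]|\le\eta_j\quad\text{whenever }|y-x|_\infty\le n-1-j.$$
It holds for $j=0$ by the definition of $\mathcal B_\eta$. It fails for $j=n-1$, because
$$|q_{n-1}[x,x]|=u_1(x)^2\prod_{i=2}^n|E_1-E_i|>\tau^2\eta^{1-1/n}=\eta_{n-1}.$$
So it holds for some $j\le n-2$ and fails for $j+1$. This gives a point $y$, with $|y-x|_\infty\le n-2$, such that $|q_{j+1}[y,y]|>\eta_j/\tau$, while $|q_j[z,z]|\le\eta_j$ for $z=y$ and all $z\sim y$.

If $b\tau\le1/2$, then (10) yields a unit lattice vector $e$ with
$$|q_j[y+e,y+e]|\le\eta_j,\qquad|q_j[y,y+e]|\ge\frac{\eta_j}{4d\tau}.\tag{11}$$
Call a point $y$ satisfying (11) a *$(j,e)$-pivot*. Each $y$ arises from at most $(2n)^d$ points $x$, and there are fewer than $2dn$ pairs $(j,e)$. Hence, for some $(j,e)$, there is a set $P\subset Q_R$ of $(j,e)$-pivots with
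$$|P|\ge c_{n,d}R^{d-1/2}.$$
The number of possible triples $(j,e,P)$ does not depend on $\eta$, so we may fix one. By symmetry, take $e=e_1$.

**Step 2: discretizing the Cauchy data.** Let $D=Q_{R+1}\setminus(Q_R+e)$, so that $|D|\le C_dR^{d-1}$. The recursion
$$u_k(x+e)=(E_k-v_x)u_k(x)-\sum_{z\sim x,\ z\ne x+e}u_k(z),\qquad x\in Q_R,\tag{12}$$
expresses $u$ as a polynomial function of $v$, $u|_D$ and $(E_k)$. Moreover, $u(z)$ involves only those $v_x$ with $x\cdot e<z\cdot e$.

Round the parameters $p=(u|_D,(E_k),(c_k))$ to a nearest point $p'$ of the grid of mesh $\eta$. There are at most $C\eta^{-n(|D|+2)}$ possible values of $p'$.

Let $v'$ be within $\eta$ of $v$. Define $u'$ and $q'_j$ from $(p',v')$ by the same formulas. Polynomials are Lipschitz on bounded sets, so the quantities in (11) change by at most $C\eta\le C\eta_j$. For small $\eta$, therefore,
$$|q_j'[y+e,y+e]|\le C\eta_j,\qquad|q_j'[y,y+e]|\ge\frac{\eta_j}{8d\tau}\qquad(y\in P).\tag{13}$$

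**Step 3: each pivot constrains one variable.** Fix $p'$. We bound the measure of the set of $v'\in[-M-1,M+1]^{Q_R}$ satisfying (13). Order the sites by their first coordinate, breaking ties arbitrarily.

Let $y\in P$, and fix the variables preceding $v'_y$. By (12),
$$u'(y)=\xi,\qquad u'(y+e)=\zeta-v'_y\,\xi,$$
where $\xi,\zeta\in\mathbb R^n$ are already determined. The polynomial $g(t)=q_j'(\zeta-t\xi,\zeta-t\xi)$ has degree at most two, and its derivative is $\dot g(t)=-2q'_j(\xi,\zeta-t\xi)$. So (13) says that
$$|g(v'_y)|\le C\eta_j,\qquad|\dot g(v'_y)|\ge\frac{\eta_j}{4d\tau}.$$
The second inequality defines at most two intervals, and $g$ is monotone on each. Together the two inequalities confine $v'_y$ to a set of measure at most $C\tau$. By Fubini's theorem, (13) defines a set of measure at most $C\tau^{|P|}$.

Summing over $p'$ and $(j,e,P)$, the $\eta$-neighbourhood of $\mathcal B_\eta\setminus\mathcal U_\tau$ has measure at most $C\eta^\theta$, where
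$$\theta=\frac{c_{n,d}}{n(n+1)}R^{d-1/2}-n\big(C_dR^{d-1}+2\big).$$
For $R$ large in terms of $n,d,K$ only, $\theta\ge K$. ∎

## 4. Proof of Theorem 1

Fix $R=R(n,d,2n)$ from Proposition 6, and put
$$\ell=2^{d+1}(R+1),\qquad L_0=4\ell,\qquad\alpha=n^{-1/2}\,2^{-d(R+1)}(2b)^{-\ell}.$$
In this section, constants depend only on $n,d,M,\rho$. Let $h(y)$ be the graph distance from $y$ to $\{x_1,\dots,x_n\}$.

We prove a slightly stronger statement, which is needed for Theorem 4. Let $r\ge0$, and let $0\le F\le1$ be a Borel function of finitely many variables $V_y$, all with $h(y)\ge r$. Then
$$\mathbb E\Big[F\prod_k\mu_{x_k}(I_k)\Big]\le C\,(\mathbb EF+2^{-r})\,\gamma^{-n(n-1)}\prod_k|I_k|.\tag{14}$$
Taking $F=1$ gives (1). Summing (1) over $x_1,\dots,x_n$ gives (2).

Until the last step, $\Lambda$ is finite. The spectrum is almost surely simple, because the discriminant of the characteristic polynomial is a nonzero polynomial in $V$. Let $\lambda_1<\lambda_2<\cdots$ be the eigenvalues, with real normalized eigenfunctions $\psi_j$.

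Call $\mathbf j=(j_1,\dots,j_n)$ *admissible* if $\lambda_{j_k}\in I_k$ for all $k$. For a set $S$ of $n$ sites, put
$$D_S(\mathbf j)=\big|\det\big(\psi_{j_k}(y)^2\big)_{y\in S,\,k\le n}\big|,\qquad\mathcal D_S=\sum_{\mathbf j\text{ admissible}}D_S(\mathbf j).$$
Set $\mathcal D_S=0$ if the spectrum is not simple.

The next lemma is the multiparameter spectral averaging of [AW], with a cruder constant.

**Lemma 7.** $\mathbb E\big[\mathcal D_S\mid V_y,\ y\notin S\big]\le(n\rho)^n\prod_k|I_k|$.

*Proof.* Fix $V$ outside $S$. On the open set of $V_S\in\mathbb R^S$ where the spectrum is simple, $\partial\lambda_j/\partial V_y=\psi_j(y)^2$. Thus $D_S(\mathbf j)$ is the absolute Jacobian of $V_S\mapsto(\lambda_{j_k})_k$. By the area formula,
$$\int\mathcal D_S\,dV_S=\int_{I_1\times\dots\times I_n}\#\{(\mathbf j,V_S):\lambda_{j_k}=E_k\text{ for all }k,\ D_S(\mathbf j)\ne0\}\,dE,$$
where $V_S$ ranges over that open set.

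For fixed $(E_k)$, the point $V_S$ determines $\mathbf j$. It is a common zero of the $n$ polynomials $\det(H-E_k)$, each of degree at most $n$ in $V_S$. This zero is nondegenerate, because
$$\frac{\partial}{\partial V_y}\det(H-E_k)=\psi_{j_k}(y)^2\prod_{i\ne j_k}(\lambda_i-E_k).$$
By Bézout's theorem there are at most $n^n$ such zeros. Finally, the density of $V_S$ is at most $\rho^n$. ∎

For a box, let $\Lambda^\circ=\{z:z+Q_{R+1}\subset\Lambda\}$. For a torus, let $\Lambda^\circ=\Lambda$.

**Lemma 8.** For every eigenfunction $\psi$ and every $x\in\Lambda$, there is $z\in\Lambda^\circ$ within graph distance $\ell$ of $x$ such that $|\psi(z)|\ge b^{-\ell}|\psi(x)|$.

*Proof.* Only the case of a box $\prod_i[1,L_i]$ with $\psi(x)\ne0$ needs an argument. Extend $\psi$ by zero. After reflections, we may assume that the $i$-th coordinate of $x$ is at most $(L_i+1)/2$ for each $i$.

For $i=1,\dots,d$ in turn, take $m_i=2^{d-i}(R+1)$ steps in direction $e_i$. The total length is at most $\ell$, so the path stays at distance at least $R+1$ from the upper faces. It remains in $\Lambda$ because $\psi\neq0$ along it. The final $i$-th coordinate is at least $1+m_i-\sum_{i'>i}m_{i'}=R+2$. ∎

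**Step 1: normalization.** Put
$$A_j=\max_y2^{-h(y)}|\psi_j(y)|,\qquad\phi_j=\psi_j/A_j.$$
Then $|\psi_j(x_k)|\le A_j$ for all $k$, and $|\phi_j|\le2^h$ everywhere.

Fix an admissible $\mathbf j$. Applying Lemma 8 at a point where the maximum is attained, we get $z_1,\dots,z_n\in\Lambda^\circ$ with
$$|\phi_{j_k}(z_k)|\ge(2b)^{-\ell}\,2^{h(z_k)}.\tag{15}$$
For $\mathbf z=(z_1,\dots,z_n)$, put $h(\mathbf z)=\max_kh(z_k)$ and $B(\mathbf z)=\bigcup_k(z_k+Q_R)$. Consider the matrix
$$Z=\big(\phi_{j_k}(y)^2\big)_{y\in B(\mathbf z),\,k\le n},$$
and let $\sigma$ be the smallest of its $n$ singular values. By (15), the largest is at least $(2b)^{-2\ell}4^{h(\mathbf z)}$.

By the Cauchy–Binet formula, the sum of the absolute values of the $n\times n$ minors of $Z$ is at least the product of its singular values. Multiplying by $\prod_kA_{j_k}^2$ gives
$$\sigma^{n-1}\prod_k\psi_{j_k}(x_k)^2\le C\,4^{-h(\mathbf z)}\sum_{S\subset B(\mathbf z),\ |S|=n}D_S(\mathbf j).\tag{16}$$

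**Step 2: small $\sigma$ forces a local event.** We claim that
$$\sigma\le\eta\le\gamma^n,\ \ \eta>0\quad\Longrightarrow\quad(V_{z_k+y})_{y\in Q_R}\in\mathcal B_\eta\ \text{ for some }k.\tag{17}$$
Indeed, there is $c$ with $\|c\|_\infty=1$ and $\|Zc\|_\infty\le\sqrt n\,\eta$. Relabel so that $|c_1|=1$, and set
$$u_k(y)=n^{-1/2}\,2^{-h(z_1)-d(R+1)}\,\phi_{j_k}(z_1+y),\qquad y\in Q_{R+1}.$$
These functions are bounded by 1 and solve (4) on $Q_R$ for the translated potential. By (15), $|u_1(0)|\ge\alpha$. The energies are separated by at least $\gamma\ge\eta^{1/n}$, and $|\sum_kc_ku_k^2|\le\eta$ on $Q_R$. This proves (17).

Since $\mathcal B_\eta$ has measure $O(\eta^{2n})$, it follows that almost surely $\sigma>0$ for every admissible $\mathbf j$.

**Step 3: removing the dependence on $V_S$.** Let $\Omega(z,S,\eta)$ be the event that some $v\in\mathcal B_\eta$ satisfies $v_y=V_{z+y}$ for all $y\in Q_R$ with $z+y\notin S$. This event does not depend on $V_S$.

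The event is described by a projection of $\mathcal B_\eta$ that forgets $m\le n$ coordinates. Over each point of this projection, the $\eta$-neighbourhood of $\mathcal B_\eta$ contains an $m$-dimensional cube of side $2\eta$. Proposition 6, with $K=2n$, therefore gives
$$\mathbb P\big(\Omega(z,S,\eta)\big)\le C\eta^{2n-m}\le C\eta^n.\tag{18}$$

Put $t_i=2^{-i}\gamma^n$ and
$$W_{\mathbf z,S}=\gamma^{-n(n-1)}+\sum_{i\ge0}\sum_{k=1}^nt_{i+1}^{-(n-1)}\,\mathbf 1_{\Omega(z_k,S,t_i)}.$$
This random variable depends only on the potential in $B(\mathbf z)\setminus S$. By (18),
$$\mathbb EW_{\mathbf z,S}\le\gamma^{-n(n-1)}+C\sum_{i\ge0}t_i\le C\gamma^{-n(n-1)}.$$
Either $\sigma>t_0$, or $t_{i+1}<\sigma\le t_i$ for some $i$. Using (17) in the second case, we get $\sigma^{-(n-1)}\le W_{\mathbf z,S}$ for every $S$.

**Step 4: averaging.** Insert this bound in (16). The tuple $\mathbf z$ depends on $\mathbf j$ and $V$, so we bound the right side by the sum over all $\mathbf z\in(\Lambda^\circ)^n$. Summing over admissible $\mathbf j$ then gives, almost surely,
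$$\prod_k\mu_{x_k}(I_k)\le C\sum_{\mathbf z}4^{-h(\mathbf z)}\sum_{S\subset B(\mathbf z),\ |S|=n}W_{\mathbf z,S}\,\mathcal D_S.$$
Since $W_{\mathbf z,S}$ does not depend on $V_S$, Lemma 7 gives
$$\mathbb E[FW_{\mathbf z,S}\mathcal D_S]\le\mathbb E[W_{\mathbf z,S}\mathcal D_S]\le C\gamma^{-n(n-1)}\prod_k|I_k|.$$
If $h(\mathbf z)+dR<r$, then $F$ depends on no variable in $B(\mathbf z)$. In that case the same argument gives an extra factor $\mathbb EF$.

The number of sets $S$ for each $\mathbf z$ is bounded, and at most $(n(2t+1)^d)^n$ tuples have $h(\mathbf z)\le t$. Hence
$$\sum_{\mathbf z}4^{-h(\mathbf z)}\le C,\qquad\sum_{h(\mathbf z)\ge r-dR}4^{-h(\mathbf z)}\le C2^{-r}.$$
This proves (14) for finite $\Lambda$.

**Step 5: infinite volume.** As $L\to\infty$, the measures $\mu_x$ for $Q_L$ converge weakly to those for $\mathbb Z^d$, because their moments converge and their supports lie in $\mathcal E$. For open $I_k$, (14) follows from the portmanteau theorem and Fatou's lemma. For Borel $I_k$, approximate from outside by open sets at mutual distance at least $\gamma/2$. ∎

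## 5. Applications

### Proof of Corollary 2

(a) We may assume $\varepsilon\le1$. For $A\subset\mathbb R^n$, let $m(A)$ be the expected number of tuples of distinct indices with $(\lambda_{j_k})_k\in A$. On the region where all coordinates differ by more than $\gamma$, (2) shows that $m$ has density at most $C\gamma^{-n(n-1)}|\Lambda|^n$.

Choose $O(1/\gamma)$ intervals of length $2\gamma$ such that any two points of $\mathcal E$ at distance at most $\gamma$ lie in one of them. By Minami's estimate, the expected number of pairs of eigenvalues at distance at most $\gamma$ is at most $C\gamma|\Lambda|^2$. So the remaining region has $m$-measure at most $C\gamma|\Lambda|^n$.

The slab $\{E\in\mathcal E^n:|c\cdot E-t|\le\varepsilon\}$ has volume $O(\varepsilon)$. Its $m$-measure is therefore at most $C|\Lambda|^n(\varepsilon\gamma^{-n(n-1)}+\gamma)$. Take $\gamma=\varepsilon^{1/(n^2-n+1)}$.

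(b) Let $A\subset\mathbb R^n$ consist of the points with distinct coordinates at which some nonzero rational polynomial vanishes. It is Lebesgue null. By (1), or by Wegner's estimate if $n=1$, almost surely $(\mu_{x_1}\otimes\dots\otimes\mu_{x_n})(A)=0$ for all $n$ and all sites. Every eigenvalue is an atom of some $\mu_x$, so no tuple of eigenvalues lies in $A$. ∎

### Proof of Corollary 3

Partition $Q_L$ into $O(L^{d/2})$ boxes with sides of order $L^{1/2}$, indexed by $p$. Let $\xi^k_{L,p}$ be the eigenvalue process of box $p$, centred and scaled as $\xi_L^k$ is. We use two facts from Minami [Mi]:

- each $\xi_L^k$ converges to a Poisson process;
- $\mathbb E\big|\xi^k_L(f)-\sum_p\xi^k_{L,p}(f)\big|\to0$ for $f\in C_c(\mathbb R)$.

The second is proved there for Poisson kernels $f$, and it extends by Wegner's estimate and density in $L^1$.

Fix nonnegative $f_1,\dots,f_n\in C_c(\mathbb R)$, and put $a_{k,p}=1-\exp(-\xi^k_{L,p}(f_k))\in[0,1]$. This is at most the number of eigenvalues of box $p$ in a window of width $O(L^{-d})$ around $E_k$. Wegner's estimate and (2) give
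$$\mathbb Ea_{k,p}=O(L^{-d/2}),\qquad\mathbb E[a_{k,p}a_{k',p}]=O(L^{-d})\quad(k\ne k').$$
Expanding the products,
$$\mathbb E\prod_k(1-a_{k,p})-\prod_k\mathbb E(1-a_{k,p})=O(L^{-d}).$$
The boxes are independent. Multiplying over $p$, the joint Laplace functional of the processes $\sum_p\xi^k_{L,p}$ differs from the product of the individual ones by $O(L^{-d/2})$. The two facts above complete the proof. ∎

### Proof of Theorem 4

(a) Put $\chi_\lambda=P_{\{\lambda\}}\delta_0$. The functional $B\mapsto\mathbb E\langle\delta_0,B\delta_0\rangle$ is a trace on bounded covariant operators. It is therefore invariant under conjugation by $e^{itH}$. Average over $t\in[0,T]$ and let $T\to\infty$. For $J\subset\mathcal J$, where the spectrum is pure point, this gives
$$\Phi(I\times J)=\mathbb E\sum_{\lambda\in J}\|P_I\dot X\chi_\lambda\|^2 .$$
Consequently, for a Borel set $A\subset\mathbb R\times\mathcal J$ with sections $A^\lambda=\{E:(E,\lambda)\in A\}$,
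$$\Phi(A)=\mathbb E\sum_{\lambda\in\mathcal J}\|P_{A^\lambda}\dot X\chi_\lambda\|^2.\tag{19}$$

The operator $\dot X$ is the strong limit of $i[H,\max(-T,\min(X_1,T))]$. Hence $P_{\{\lambda\}}\dot XP_{\{\lambda\}}=0$, and by (19) the diagonal in $\mathbb R\times\mathcal J$ carries no mass.

Now let $A$ be Lebesgue null and disjoint from the diagonal. By (1), almost surely $(\mu_x\otimes\mu_0)(A)=0$ for every $x$. If $\chi_\lambda\ne0$, then $\lambda$ is an atom of $\mu_0$, so $\mu_x(A^\lambda)=0$ for every $x$. Thus $P_{A^\lambda}=0$, and (19) gives $\Phi(A)=0$. The symmetry of $\Phi$ handles $\mathcal J\times\mathbb R$.

(b) We have $|\chi_\lambda(y)|^2\le\mu_0(\{\lambda\})\mu_y(\{\lambda\})$ and $\|P_I\dot X\delta_y\|^2\le2\sum_\pm\mu_{y\pm e_1}(I)$. Expand $\chi_\lambda$ in the basis $(\delta_y)$ and apply the Cauchy–Schwarz inequality. On $\mathbb R\times\mathcal J$ this gives
$$\Phi\le C\sum_{y,\pm}(1+|y|)^{d+1}\,\Phi_{y,\pm},\tag{20}$$
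where
$$\Phi_{y,\pm}(I\times J)=\mathbb E\Big[\mu_{y\pm e_1}(I)\int_J\mu_0(\{\lambda\})\,\mu_y(d\lambda)\Big].$$
For $|y|_\infty\le1$, (1) bounds the density of $\Phi_{y,\pm}$ off the diagonal by $C|E-E'|^{-2}$.

For other $y$, put $r=\lfloor|y|_\infty/2\rfloor$ and
$$f_r(\lambda)=\min\Big\{1,\ 2d\sum_{x\in\partial Q_r}|G_{Q_r}(0,x;\lambda)|\Big\},$$
with $f_r=1$ at eigenvalues of the operator on $Q_r$. Expressing a normalized eigenfunction at $0$ through its values just outside $Q_r$ shows that $\mu_0(\{\lambda\})\le f_r(\lambda)$. By (FM), $\mathbb Ef_r(\lambda)\le Ce^{-cr}$ for $\lambda\in\mathcal J$.

The function $f_r$ is upper semicontinuous. So each point of $\mathcal J$ has a compact neighbourhood $J_0$ for which $F=\sup_{J_0}f_r$ satisfies $\mathbb EF\le2Ce^{-cr}$. This $F$ depends only on sites at distance at least $r-1$ from $\{y,y\pm e_1\}$.

Apply (14) with $n=2$ to rectangles $I\times J$ with $J\subset J_0$. It follows that, off the diagonal, $\Phi_{y,\pm}$ has density at most $Ce^{-c'|y|}|E-E'|^{-2}$ for some $c'>0$. Summing in (20) proves (b).

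(c) In (3), one of $E,E'$ lies within $|E-E'|/2$ of $E_F$. For frequencies in the stated range, parts (a) and (b) therefore apply on the whole domain of integration. For fixed $\nu=E-E'\neq0$, the variable $E$ ranges over an interval of length $|\nu|$. By Fubini's theorem, $\Sigma_{E_F}$ has a density there, bounded by $\pi|\nu|^{-1}\cdot|\nu|\cdot C\nu^{-2}$. ∎
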